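\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}

\title[The no shrinking breather theorem]{The no shrinking breather theorem for complete Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every complete shrinking breather is a shrinking gradient Ricci soliton. No curvature condition is imposed, so this removes the lower Ricci bound from a theorem of Cheng and Zhang. We also prove that the vector field of every complete shrinking Ricci soliton is complete and is the sum of a gradient and a Killing field. Both results rest on a distance distortion estimate which involves only the scalar curvature along two curves, and which makes Perelman's $\cL$-geometry available on all complete Ricci flows. As a further application, a locally uniformly Type I ancient solution loses no reduced volume in converging to its asymptotic soliton.
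\end{abstract}

\maketitle

\section{Introduction}

Perelman \cite{P} showed that, up to diffeomorphisms and scalings, the only periodic orbits of the Ricci flow on a closed manifold are fixed points, and that these are gradient solitons. This paper proves the shrinking case of his theorem on all complete manifolds. Manifolds are connected and without boundary, and flows are smooth up to the endpoints of their time intervals. A flow is \emph{complete} if each of its time slices is complete.

\begin{defn}\label{def_breather}
A Ricci flow $(M^n,g(t))_{t\in[t_1,t_2]}$ is a \emph{breather} if
\[
\phi^*g(t_2)=\alpha g(t_1)
\]
for a diffeomorphism $\phi$ of $M$ and a number $\alpha>0$. It is shrinking, steady, or expanding according as $\alpha<1$, $\alpha=1$, or $\alpha>1$.
\end{defn}

\begin{defn}
A \emph{shrinking Ricci soliton} is a Riemannian manifold $(M,g)$ with a smooth vector field $X$ such that
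\[
Ric+\tfrac12L_Xg=\tfrac12g,
\]
where $L_X$ is the Lie derivative. It is \emph{complete} if $g$ is complete, and \emph{gradient} if $X=\nabla f$ for some function $f$.
\end{defn}

If $X$ is complete, with flow $\Theta_s$, then $g(t)=|t|\,\Theta_{-\log|t|}^*g$ is a Ricci flow for $t<0$, the \emph{canonical form} of the soliton. For complete gradient solitons the completeness of $X$ is a theorem of Z.-H. Zhang \cite{Zz}. We do not assume it for other solitons.

Perelman's proof uses a minimizer of the $\mathcal W$-functional, which a noncompact manifold need not have. Under conditions at infinity, minimizers were obtained and applied by Q. S. Zhang \cite{Zq} to breathers and by Rimoldi and Veronelli \cite{RV} to solitons. Lu and Zheng \cite{LZ} instead extended the breather to an ancient solution and blew it down. In this way Y. Zhang \cite{Zy} treated breathers with bounded curvature, and Cheng and Zhang \cite[Theorem 1.3]{CZ1} treated those with Ricci curvature bounded from below. As far as we know, the last result has remained the most general one. Our main theorem needs no curvature hypothesis.

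\begin{thm}\label{main}
Every complete shrinking breather is, up to parabolic scaling and translation in time, a part of the canonical form of a shrinking gradient Ricci soliton.
\end{thm}

Neither completeness nor connectedness can be omitted; see Section \ref{sec_remarks}. The expanding analogue is false, by examples of Topping \cite{T2}. We make no claim about steady breathers.

Theorem \ref{main} transfers the theory of gradient shrinkers to breathers. For instance, complete gradient shrinkers have finite fundamental group \cite{W} and at most Euclidean volume growth \cite{CaZ}, so we obtain the following.

\begin{cor}
A complete shrinking breather has finite fundamental group, and each of its time slices has at most Euclidean volume growth.
\end{cor}

Naber \cite{N} proved that a complete shrinking soliton with bounded curvature admits a gradient structure. Cheng and Zhang \cite{CZ1} proved this assuming a lower Ricci bound and the completeness of $X$, and they noted that it was not known whether $X$ is always complete. We remove both assumptions.

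\begin{thm}\label{main_soliton}
Let $(M,g,X)$ be a complete shrinking Ricci soliton. Then there is a smooth function $f$ with $Ric+\nabla^2f=\frac12g$. Moreover, $X-\nabla f$ is a Killing field and $X$ is complete.
\end{thm}

This is not a corollary of Theorem \ref{main}, because there is no canonical form until $X$ is known to be complete. We prove the two theorems together by allowing an arbitrary drift term in the Ricci flow equation.

The method also applies to the locally uniformly Type I ancient solutions of \cite[Definition 4.1]{CZ1}. In the next statement $\tau$ is the backward time, and $l$ and $\cV$ are the reduced distance and the reduced volume based at a point $(p,0)$.

\begin{thm}\label{main_ancient}
Let $(M^n,g(\tau))_{\tau\in[0,\infty)}$ be a complete ancient Ricci flow. Let $\tau_i\to\infty$ and $x_i\in M$, and put $g_i(\tau)=\tau_i^{-1}g(\tau_i\tau)$. Assume that
\begin{enumerate}[(1)]
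\item $\sup_i l(x_i,\tau_i)<\infty$;
\item $\limsup_{i}\sup_{B_{g_i(1)}(x_i,r)\times[1,2]}|Rm_{g_i}|<\infty$ for every $r>0$;
\item $\liminf_i\operatorname{inj}(g_i(1),x_i)>0$.
\end{enumerate}
Then a subsequence of $(M,g_i(\tau),x_i)_{\tau\in[1,2)}$ converges smoothly to the canonical form $(N,g_\infty(\tau),x_\infty)$ of a complete shrinking gradient Ricci soliton. For $\tau\in(1,2)$ the functions $l(\cdot,\tau_i\tau)$ converge to a potential function $f$, and
\begin{equation}\label{noloss}
\int_N(4\pi\tau)^{-\frac n2}e^{-f}\,dg_\infty(\tau)=\lim_{s\to\infty}\cV(s).
\end{equation}
\end{thm}

With a lower Ricci bound on each time slice, the convergence is \cite[Theorem 6.1]{CZ1}. The identity (\ref{noloss}) answers the question in \cite[Section 7.1]{CZ1}. See \cite{CMZ} for asymptotic solitons and their entropy when the curvature is bounded on compact time intervals.

The main difficulty is that a curve of bounded $\cL$-energy might travel arbitrarily far, so that minimizing $\cL$-geodesics might not exist. The following estimate rules this out. We write $d_t$ for the distance of $g(t)$ and $R_+=\max\{R,0\}$.

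\begin{thm}\label{main_distance}
Let $(M^n,g(t))_{t\in[a,b]}$ be a complete Ricci flow, and let $\gamma_1,\gamma_2:[a,b]\to M$ be absolutely continuous. Then
\begin{equation}\label{distance}
\begin{split}
d_a\big(\gamma_1(a),\gamma_2(a)\big)\le{}&d_b\big(\gamma_1(b),\gamma_2(b)\big)+4\sqrt{2n(b-a)}\\
&+\sum_{j=1}^2\int_a^b\sqrt{R_+(\gamma_j(t),t)+|\dot\gamma_j(t)|^2_{g(t)}}\,dt.
\end{split}
\end{equation}
\end{thm}

The coefficient $1$ of the integrals is optimal. Earlier distance estimates in terms of the scalar curvature, such as those of \cite{BZ} and \cite[Lemma 4.3]{WZ}, concern flows of bounded curvature and depend on an entropy bound. Theorem \ref{main_distance} also shows that the $\cL$-completeness hypothesis of Cheng and Zhang \cite{CZ2} holds on every complete Ricci flow.

We prove (\ref{distance}) by running the heat equation from a distance function and bounding the Laplacian of the solution $u$ in terms of $R$. The idea of controlling $\Delta u$ by $R$ is due to Bamler and Zhang \cite{BZ}. The closest earlier estimate is in the work of Huang and Peng \cite{HP1,HP2} on entropy monotonicity and pseudolocality for complete flows. They use the supersolution $R+2\operatorname{div}Y-|Y|^2$, where $Y$ solves a vector heat equation. When $R\ge-K$ they prove
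\[
|\Delta u|\le\sup|\Delta u_0|+2\sup|\nabla u_0|\sqrt{R+K},
\]
where $u_0$ is the initial value \cite[Lemma 3.1]{HP2}. We have no control on the Laplacian of a distance function, so we need a bound that does not involve $\Delta u_0$. A variant of their supersolution gives such a bound, with a singularity that is integrable in time. Once (\ref{distance}) is known, $l$ is proper, and we use $l$ itself to cut off all integrals.

Section 2 introduces flows with drift and collects the local tools. Section 3 attaches an ancient solution to a breather or a soliton. Section 4 proves Theorem \ref{main_distance}, and Section 5 applies it to the reduced distance and the reduced volume. Theorems \ref{main}, \ref{main_soliton}, and \ref{main_ancient} are proved in Section 6. Section 7 treats $\cL$-completeness and sharpness.

\section{Preliminaries on Flows with Drift and $\cL$-geometry}

A \emph{Ricci flow with drift} is a smooth family $(g(t),Z(t))$ of metrics and vector fields on $M$ satisfying
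\begin{equation}\label{drift}
\partial_tg+L_Zg=-2Ric.
\end{equation}
It is \emph{complete} if every $g(t)$ is complete; nothing is required of $Z$. We define the heat operator and the velocity of a curve $\gamma(t)$ by
\[
\Box=\partial_t+Z-\Delta,\qquad\dot\gamma=\frac{d\gamma}{dt}-Z.
\]
A nonzero $Z$ is needed only for Theorem \ref{main_soliton}.

The drift can be removed locally. Let $\chi\in C_c^\infty(M)$ equal $1$ on an open set $U$, and let $\Psi_t$ be the diffeomorphisms generated by $\chi Z$. Then $\Psi_t^*g(t)$ solves the Ricci flow equation on $\{(x,t):\Psi_t(x)\in U\}$, and there $\Box$ and $\dot\gamma$ correspond to the usual heat operator and velocity. Hence pointwise evolution equations, and variation formulas along a compact curve, carry over to (\ref{drift}). In particular, if $\Box u=0$, then
\begin{equation}\label{evolution}
\Box R=2|Ric|^2,\quad\Box|\nabla u|^2=-2|\nabla^2u|^2,\quad\Box\Delta u=2\langle Ric,\nabla^2u\rangle.
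\end{equation}

For $Z=0$, the next lemma is essentially \cite[Lemma 8.3]{P}, and the one after it is Chen's localization argument \cite{C}; see also \cite[Proposition 2.2]{HP1}. We give the proofs to show that the drift does no harm.

\begin{lem}\label{barrier}
Let $(M,g,Z)_{t\in[a,b]}$ be complete, let $o\in M$, and put $r(x,t)=d_t(o,x)$. Then $r$ is continuous and proper on $M\times[a,b]$. Moreover, there is $\Lambda>0$ such that, at each point where $r\ge2$, some smooth local function $\bar r$ of space and time touches $r$ from above and satisfies $|\nabla\bar r|=1$ and $\Box\bar r\ge-\Lambda$ at that point.
\end{lem}

\begin{proof}
Fix $t_0$ and $A>0$. The closure of $B_{g(t_0)}(o,2A)$ is compact, so $g(t)\to g(t_0)$ uniformly on it as $t\to t_0$. Thus $B_{g(t)}(o,A)\subset B_{g(t_0)}(o,2A)$ for $t$ near $t_0$, and $r(\cdot,t)\to r(\cdot,t_0)$ uniformly on $B_{g(t_0)}(o,A)$. Since $[a,b]$ is compact, the first assertion follows.

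Suppose $r=r(x,t)\ge2$, and let $\sigma:[0,r]\to M$ be a minimizing $g(t)$-geodesic from $o$ to $x$. Then $x$ is not in the cut locus of $\sigma(1)$. For $y$ near $x$, follow $\sigma|_{[0,1]}$ by the minimizing $g(t)$-geodesic from $\sigma(1)$ to $y$, and let $\bar r(y,t')$ be the $g(t')$-length of this path. At $(x,t)$ we have $\nabla\bar r=\sigma'(r)$. Since $\frac12L_Zg(\sigma',\sigma')=\langle Z,\sigma'\rangle'$, we also have
\[
(\partial_t+Z)\bar r=-\int_0^rRic(\sigma',\sigma')\,ds+\langle Z,\sigma'(0)\rangle.
\]
The second variation formula, with $\zeta(s)=\min\{(s-1)_+,1\}$, gives
\[
\Delta\bar r\le n-1-\int_0^r\zeta^2Ric(\sigma',\sigma')\,ds.
\]
So we may take $\Lambda=n+2\sup_{\{r\le2\}}|Ric|+\sup_t|Z(o,t)|$.
\end{proof}

\begin{lem}\label{maximum}
Let $(M,g,Z)_{t\in[a,b]}$ be complete and let $c>0$. If $w$ is smooth on $M\times[a,b]$ and $\Box w\le-cw^2$ wherever $w>0$, then
\[
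w\le\frac1{c(t-a)}\qquad\text{and}\qquad w\le\sup_Mw_+(\cdot,a).
\]
\end{lem}

\begin{proof}
Choose a smooth nonincreasing function $\varphi$ with $\varphi=1$ on $(-\infty,1]$, $\varphi=0$ on $[2,\infty)$, $(\varphi')^2\le C\varphi$, and $|\varphi''|\le C$. For $A>2+\Lambda(b-a)$ put
\[
\eta=\varphi\left(\frac{r+\Lambda(t-a)}A\right).
\]
This function has compact support and equals $1$ near $\{r\le2\}$. By Lemma \ref{barrier}, at each point where $\eta>0$ it is touched from below by a smooth function $\tilde\eta$ with
\[
\Box\tilde\eta+2|\nabla\tilde\eta|^2/\tilde\eta\le\delta:=3CA^{-2}
\]
at that point. Let $h(t)$ be either $t-a$ or $1$. If $h\eta w$ has a positive maximum at a time $t>a$, then $\nabla w=-w\nabla\tilde\eta/\tilde\eta$ there, and
\[
0\le\Box(h\tilde\eta w)\le h'\eta w+\delta hw-ch\eta w^2.
\]
Hence $c\,h\eta w\le h'+\delta h$ at that point. Letting $A\to\infty$, the two choices of $h$ give the two assertions.
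\end{proof}

Taking $w=-R$ and $c=2/n$, we recover Chen's bound
\begin{equation}\label{chen}
R\ge-\frac n{2(t-a)}.
\end{equation}
In particular, $R\ge0$ on every complete ancient flow with drift.

For $\cL$-geometry we use the backward time $\tau=t_0-t$, and we write $g(\tau)$ and $Z(\tau)$ for the flow at that time. Then
\[
\partial_\tau g=2Ric+L_Zg,
\]
and we put $D_\tau=\partial_\tau-Z$ and $\dot\gamma=\frac{d\gamma}{d\tau}+Z$. The speed $|\dot\gamma|$ is the same in both conventions. For a Lipschitz function $\varphi$ with compact support in $M\times[\tau_1,\tau_2]$, the divergence theorem gives
\begin{equation}\label{transport}
\int_M\varphi\,dg\,\Big|_{\tau_1}^{\tau_2}=\int_{\tau_1}^{\tau_2}\!\int_M(D_\tau\varphi+R\varphi)\,dg\,d\tau.
\end{equation}

Fix $p\in M$. We consider curves $\gamma:[0,\tau]\to M$ for which $\beta(\sigma)=\gamma(\sigma^2)$ is of class $W^{1,2}$, and we set
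\begin{equation}\label{energy}
\begin{split}
\cL(\gamma)&=\int_0^\tau\sqrt s\,\big(R+|\dot\gamma|^2\big)\,ds\\
&=\int_0^{\sqrt\tau}\Big(2\sigma^2R+\tfrac12|\beta'+2\sigma Z|^2\Big)\,d\sigma.
\end{split}
\end{equation}
The reduced distance $l(x,\tau)$ is the infimum of $\cL(\gamma)/(2\sqrt\tau)$ over curves from $p$ to $x$. The reduced volume is
\[
\cV(\tau)=\int_Mv\,dg(\tau),\qquad v=(4\pi\tau)^{-\frac n2}e^{-l}.
\]
We use two computations of Perelman.

\begin{lem}[{\cite[Section 7.1]{P}; see also \cite{KL}}]\label{variation}
Suppose that the infimum defining $l(x,\tau)$ is attained. If $l$ is differentiable at $(x,\tau)$, then at that point
\begin{equation}\label{HJ}
2D_\tau l+|\nabla l|^2-R+\frac l\tau=0.
\end{equation}
If $l(\cdot,\tau)$ has a second order Taylor expansion at $x$, then at that point
\begin{equation}\label{laplace}
2\Delta l-|\nabla l|^2+R+\frac{l-n}\tau\le0.
\end{equation}
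\end{lem}

These follow from the first and second variation formulas, by comparing a minimizer with nearby curves. They involve the flow only near the graph of that minimizer, so no global assumption enters and a drift is allowed. The second computation is pointwise.

\begin{lem}[{\cite[Proposition 9.1]{P}}]\label{harnack}
If $u=(4\pi\tau)^{-\frac n2}e^{-f}$ is a smooth solution of $(D_\tau-\Delta+R)u=0$, then
\begin{multline*}
(D_\tau-\Delta+R)\Big[\big(\tau(2\Delta f-|\nabla f|^2+R)+f-n\big)u\Big]\\
=-2\tau\Big|Ric+\nabla^2f-\frac g{2\tau}\Big|^2u.
\end{multline*}
\end{lem}

\section{Construction of the Ancient Solution}

This section adapts the construction of \cite{LZ,Zy,CZ1} to flows with drift. Both a shrinking breather and a shrinking soliton produce a complete flow $(\hat g(s),\hat Z(s))$ in backward time $s\in(0,\infty)$ such that
\begin{equation}\label{selfsimilar}
\hat g(\lambda s)=\lambda\,\phi^*\hat g(s),\qquad\hat Z(\lambda s)=\lambda^{-1}\phi^*\hat Z(s)
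\end{equation}
for a number $\lambda>1$ and a diffeomorphism $\phi$.

For a soliton $(M,g,X)$, take $\hat g(s)=sg$, $\hat Z(s)=X/s$, $\phi=\mathrm{id}$, and $\lambda=2$.

For a breather, take $\lambda=1/\alpha$ and $\hat Z=0$. After scaling and translating time we have $[t_1,t_2]=[-\lambda,-1]$. Put $\hat g(s)=g(-s)$ on $[1,\lambda]$, so that $\hat g(\lambda)=\lambda\phi^*\hat g(1)$, and extend $\hat g$ to $(0,\infty)$ by (\ref{selfsimilar}). The pieces agree at the junctions $s=\lambda^k$. The Ricci flow equation expresses every one-sided time derivative at a junction in terms of the metric at that time. Hence $\hat g$ is smooth.

Given an ancient flow $(g(\tau),Z(\tau))_{\tau\ge0}$ and numbers $\tau_i\to\infty$, we write
\begin{equation}\label{rescale}
g_i(\tau)=\tau_i^{-1}g(\tau_i\tau),\quad Z_i(\tau)=\tau_iZ(\tau_i\tau),\quad l_i(\cdot,\tau)=l(\cdot,\tau_i\tau).
\end{equation}
Then $(g_i,Z_i)$ is a flow with drift. Its reduced distance is $l_i$ and its reduced volume is $\cV(\tau_i\tau)$.

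\begin{prop}\label{ancient}
Assume (\ref{selfsimilar}), and let $(g,Z)(\tau)=(\hat g,\hat Z)(1+\tau)$ for $\tau\ge0$. Put $\tau_i=\lambda^i$, $\Phi_i=\phi^{-i}$, and $x_i=\Phi_i(p)$. Then $\sup_il(x_i,\tau_i)<\infty$, and $\Phi_i^*(g_i,Z_i)\to(\hat g,\hat Z)$ in $C^\infty_{\mathrm{loc}}(M\times(0,\infty))$.
\end{prop}

\begin{proof}
By (\ref{selfsimilar}), $\Phi_i^*(g_i,Z_i)(\tau)=(\hat g,\hat Z)(\tau+\lambda^{-i})$. This gives the convergence.

Choose a smooth path $c:[1,\lambda]\to M$ from $p$ to $\phi^{-1}(p)$ which is constant near both ends. Extend it to $[1,\infty)$ by $c(\lambda s)=\phi^{-1}(c(s))$. The function
\[
e(s)=R_{\hat g(s)}(c(s))+|c'(s)+\hat Z(s)|^2_{\hat g(s)}
\]
satisfies $e(\lambda s)=e(s)/\lambda$, so $e(s)\le C/s$. Therefore
\[
l\big(c(1+\tau),\tau\big)\le\frac1{2\sqrt\tau}\int_0^\tau\frac{C\sqrt s}{1+s}\,ds\le C.
\]
Finally, $c(1+\tau_i)=\phi^{-i}(c(1+\lambda^{-i}))=x_i$ for large $i$.
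\end{proof}

\section{The Distance Distortion Estimate}

In this section $(M^n,g,Z)_{t\in[a,b]}$ is a complete flow with drift, in forward time. We put
\[
m(t)=\frac n{2(t-a)},
\]
so that $R+m\ge0$ by (\ref{chen}).

\begin{prop}\label{heat}
Let $u_0\in C_c^\infty(M)$ satisfy $|\nabla u_0|_{g(a)}\le1$. Then there is a smooth solution of $\Box u=0$ on $M\times[a,b]$ with $u(\cdot,a)=u_0$, such that $|\nabla u|\le1$ and, for $t>a$,
\begin{equation}\label{key}
|\Delta u|\le\big(\sqrt{R+m}+\sqrt m\,\big)\sqrt{1-|\nabla u|^2}.
\end{equation}
\end{prop}

\begin{proof}
Solve the equation with zero boundary values on an exhaustion of $M$ by smooth precompact domains containing the support of $u_0$, or on $M$ itself if $M$ is closed. The solutions are bounded by $\sup|u_0|$. By interior Schauder estimates up to the initial time, a subsequence converges to a smooth solution $u$ with $u^2\le S:=\sup u_0^2$.

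For the gradient bound we use Shi's auxiliary function \cite{Sh}; compare \cite[Lemma 3.1]{HP2}. Let $A>7S$ and $G=(A+u^2)|\nabla u|^2$. By (\ref{evolution}),
\[
\Box G=-2|\nabla u|^4-2(A+u^2)|\nabla^2u|^2-8u\,\nabla^2u(\nabla u,\nabla u).
\]
The last term is at most $|\nabla u|^4+16u^2|\nabla^2u|^2$. Hence
\[
\Box G\le-|\nabla u|^4\le-(A+S)^{-2}G^2.
\]
Lemma \ref{maximum} gives $A|\nabla u|^2\le G\le A+S$. Letting $A\to\infty$, we obtain $|\nabla u|\le1$.

Now fix $\varepsilon>0$ and $k\in\mathbb R$, and consider
\[
P=(1+\varepsilon)R+2k\Delta u+k^2\big(1-|\nabla u|^2\big).
\]
By (\ref{evolution}),
\[
\Box P=2\varepsilon|Ric|^2+2|Ric+k\nabla^2u|^2\ge\frac2n\Big(\varepsilon R^2+(R+k\Delta u)^2\Big).
\]
Since $|\nabla u|\le1$, we have $-P\le(1-\varepsilon)R-2(R+k\Delta u)$. Wherever $P<0$, the Cauchy--Schwarz inequality therefore gives
\[
P^2\le\Big(\frac{(1-\varepsilon)^2}\varepsilon+4\Big)\Big(\varepsilon R^2+(R+k\Delta u)^2\Big)\le\frac{(1+\varepsilon)^2}\varepsilon\cdot\frac n2\,\Box P.
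\]
Lemma \ref{maximum}, applied to $-P$, yields $P\ge-(1+\varepsilon)^2m/\varepsilon$. That is,
\[
k^2\big(1-|\nabla u|^2\big)+2k\Delta u+(1+\varepsilon)(R+m)+(1+\varepsilon^{-1})m\ge0.
\]
At each point this holds for all $k$, so the discriminant is nonpositive:
\[
(\Delta u)^2\le\big(1-|\nabla u|^2\big)\Big((1+\varepsilon)(R+m)+(1+\varepsilon^{-1})m\Big).
\]
The infimum of the last factor over $\varepsilon>0$ is $(\sqrt{R+m}+\sqrt m)^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_distance}]
We prove (\ref{distance}) for all complete flows with drift. Let $u$ be as in Proposition \ref{heat} and let $\gamma$ be absolutely continuous. For almost every $t$,
\begin{align*}
\Big|\frac d{dt}u(\gamma(t),t)\Big|&=\big|\Delta u+\langle\nabla u,\dot\gamma\rangle\big|\\
&\le\sqrt{R_+}\sqrt{1-|\nabla u|^2}+|\dot\gamma|\,|\nabla u|+2\sqrt m\\
&\le\sqrt{R_++|\dot\gamma|^2}+2\sqrt m.
\end{align*}
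We integrate this along $\gamma_1$ and $\gamma_2$. Since $\int_a^b2\sqrt m\,dt=2\sqrt{2n(b-a)}$ and $u(\cdot,b)$ is $1$-Lipschitz, $u_0(\gamma_1(a))-u_0(\gamma_2(a))$ is at most the right-hand side of (\ref{distance}).

Let $d=d_a(\gamma_1(a),\gamma_2(a))$. The function $\big(d-d_a(\gamma_1(a),\cdot)\big)_+$ is $1$-Lipschitz, and it has compact support because $g(a)$ is complete. By smoothing, it is a uniform limit of admissible functions $u_0$. Its values at $\gamma_1(a)$ and $\gamma_2(a)$ differ by $d$, and (\ref{distance}) follows.
\end{proof}

\section{Estimates on the $l$-distance}

In this section $(M^n,g,Z)_{\tau\in[0,T]}$ is a complete flow with drift, in backward time, and $R\ge-K$ for a constant $K\ge0$. By (\ref{chen}), such a $K$ exists whenever the flow extends as a complete flow beyond $T$, and $K=0$ works for ancient flows. For Ricci flows with a lower Ricci bound, the existence of minimizers and the monotonicity of $\cV$ were proved by Ye \cite{Y}.

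\begin{prop}\label{proper}
\begin{enumerate}[(1)]
\item Let $E\subset M$ be compact and $A\in\mathbb R$. All curves $\gamma:[0,\tau]\to M$ with $\tau\le T$, $\gamma(0)\in E$, and $\cL(\gamma)\le A$ lie in one compact subset of $M$.
\item The infimum defining $l(x,\tau)$ is attained for all $x\in M$ and $\tau\in(0,T]$.
\item For all $x,y\in M$ and $\tau\in(0,T]$,
\begin{equation}\label{quadratic}
\frac{d_{g(\tau)}(x,y)}{2\sqrt\tau}\le\sqrt{l(x,\tau)+\tfrac13K\tau}+\sqrt{l(y,\tau)+\tfrac13K\tau}+2\sqrt{2n}.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Since $R_+\le R+K$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
\int_0^\tau\sqrt{R_++|\dot\gamma|^2}\,ds\le(2\sqrt\tau)^{\frac12}\Big(\cL(\gamma)+\tfrac23K\tau^{\frac32}\Big)^{\frac12}.
\end{equation}
Apply (\ref{distance}) to $\gamma|_{[0,s]}$ and the constant curve at $\gamma(0)$. These curves meet at the later forward time. So $d_{g(s)}(\gamma(s),\gamma(0))\le C$, where $C$ depends only on $A$, $E$, and the flow. Part (1) follows from the properness in Lemma \ref{barrier}.

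By (1), a minimizing sequence for $l(x,\tau)$ stays in a compact set. By (\ref{energy}), the corresponding curves $\beta$ are bounded in $W^{1,2}$. A subsequence converges uniformly and weakly, and the limit is a minimizer by lower semicontinuity. It is smooth in $\sigma$ by the Euler--Lagrange equation. This proves (2).

For (3), apply (\ref{distance}) and (\ref{CS}) to minimizers ending at $x$ and $y$.
\end{proof}

The next lemma is the usual semiconcavity argument of the calculus of variations. As in \cite[Proposition 5.1]{CZ1}, what matters is that the constants are local.

\begin{lem}\label{semiconcave}
Let $B_1\subset B_2$ be concentric coordinate balls of radii $1$ and $2$ in a chart of $M$. Let $J\subset(0,T)$ be a compact interval and $J'$ a compact interval in its interior. Suppose $l\le A$ on $B_1\times J'$. Then on this set $l$ is $C$-Lipschitz and $l-C(|x|^2+\tau^2)$ is concave. The constant $C$ depends only on $n,A,K,J,J'$, and the $C^4(B_2\times J)$ norms of the components of $g$, $g^{-1}$, and $Z$.
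\end{lem}

\begin{proof}
All constants below have the stated dependence. Let $\gamma$ be a minimizer ending at $(x,\tau)\in B_1\times J'$. Since $R\ge-K$,
\[
|\cL(\gamma)|+\int_0^\tau\sqrt s\,|\dot\gamma|^2ds\le C.
\]
If $\gamma$ stays in $B_2$ on $[\tau-\delta,\tau]\subset J$, then its coordinate velocity satisfies $\int_{\tau-\delta}^\tau|\gamma'|^2ds\le C$, so $\gamma$ moves by at most $C\sqrt\delta$ on this interval. We can therefore fix a controlled $\delta>0$ with $[\tau-\delta,\tau]\subset J$ and $\gamma([\tau-\delta,\tau])\subset B_{3/2}$.

Put $\theta(s)=(s-\tau+\delta)/\delta$. For $(y,h)\in\mathbb R^n\times\mathbb R$ with $|y|+|h|\le c$, replace the last segment of the graph of $\gamma$ by
\[
s\longmapsto\big(\gamma(s)+\theta(s)y,\ s+\theta(s)h\big),\qquad s\in[\tau-\delta,\tau].
\]
The result is the graph of a curve ending at $(x+y,\tau+h)$. The energy of the new segment is
\[
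\int_{\tau-\delta}^\tau F\Big(\gamma+\theta y,\ s+\theta h,\ \frac{\gamma'+y/\delta}{1+h/\delta}\Big)\Big(1+\frac h\delta\Big)\,ds,
\]
where $F(z,s,q)=\sqrt s\,\big(R+|q+Z|_g^2\big)(z,s)$. The function $F$ is a quadratic polynomial in $q$ whose coefficients are bounded in $C^2$. So this integral and its first two derivatives in $(y,h)$ are bounded by $C\int_{\tau-\delta}^\tau(1+|\gamma'|^2)\,ds\le C$. Dividing the total energy by $2\sqrt{\tau+h}$, we find a vector $\xi$ with $|\xi|\le C$ such that
\[
l(x+y,\tau+h)\le l(x,\tau)+\xi\cdot(y,h)+C(|y|^2+h^2).
\]
This holds at every point of the convex set $B_1\times J'$ with the same $c$ and $C$, which gives both assertions.
\end{proof}

Test curves show that $l$ is locally bounded above. Hence $l$ is locally Lipschitz and semiconcave on $M\times(0,T)$. By Lemma \ref{variation} and Rademacher's theorem, (\ref{HJ}) holds almost everywhere. By Alexandrov's theorem, (\ref{laplace}) holds almost everywhere on each time slice. The singular part of the Hessian of a semiconcave function is nonpositive, so (\ref{laplace}) also holds in the sense of distributions. Thus for each $\tau\in(0,T)$ there is a nonnegative Radon measure $\nu_\tau$ such that
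\begin{equation}\label{nu}
\int_M\varphi\,d\nu_\tau=\int_M\Big(2\langle\nabla l,\nabla\varphi\rangle+\Big(|\nabla l|^2-R-\frac{l-n}\tau\Big)\varphi\Big)\,dg
\end{equation}
for all compactly supported Lipschitz functions $\varphi$.

\begin{prop}\label{volume}
The reduced volume is finite and nonincreasing on $(0,T)$. More precisely, for $0<\tau_1<\tau_2<T$,
\begin{equation}\label{monotone}
\cV(\tau_1)-\cV(\tau_2)=\frac12\int_{\tau_1}^{\tau_2}\!\int_Mv\,d\nu_\tau\,d\tau.
\end{equation}
Moreover, for each $\tau\in(0,T)$,
\begin{equation}\label{moment}
\int_M\Big(|\nabla l|^2+R+\frac{l-n}\tau\Big)v\,dg=-\int_Mv\,d\nu_\tau\le0,
\end{equation}
and each term on the left is integrable.
\end{prop}

\begin{proof}
By Proposition \ref{proper}(1), the sublevel sets of $l$ in $M\times[\tau_1,\tau_2]$ are compact. So for $\varepsilon>0$ the function $\varphi_\varepsilon=(e^{-l}-\varepsilon)_+$ is Lipschitz with compact support there. Let $\chi_\varepsilon$ be the indicator function of $\{e^{-l}>\varepsilon\}$. Taking $\varphi=\varphi_\varepsilon$ in (\ref{nu}) gives
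\begin{equation}\label{tested}
\int_M\varphi_\varepsilon\,d\nu_\tau+\int_M\Big(\chi_\varepsilon(e^{-l}+\varepsilon)|\nabla l|^2+\Big(R+\frac{l-n}\tau\Big)\varphi_\varepsilon\Big)\,dg=0.
\end{equation}
With $Q=n+KT+1$ we have
\[
R+\frac{l-n}\tau\ge(R+K)+\frac{1+(l-Q)_+}\tau-\frac{(Q-l)_+}\tau.
\]
Consequently,
\[
\int_M\Big(|\nabla l|^2+(R+K)+\frac{1+(l-Q)_+}\tau\Big)\varphi_\varepsilon\,dg\le\frac1\tau\int_M(Q-l)_+e^{-l}\,dg.
\]
The right-hand side is bounded on $[\tau_1,\tau_2]$ because $\{l\le Q\}$ is compact. All terms on the left are nonnegative. Since $l\ge-KT/3$, monotone convergence yields
\begin{equation}\label{integrable}
\sup_{\tau\in[\tau_1,\tau_2]}\int_M\big(1+|l|+|R|+|\nabla l|^2\big)e^{-l}\,dg<\infty.
\end{equation}
As $\varepsilon\chi_\varepsilon\le e^{-l}$, we can now let $\varepsilon\to0$ in (\ref{tested}) and obtain (\ref{moment}).

Next apply (\ref{transport}) to $(4\pi\tau)^{-\frac n2}\varphi_\varepsilon$. By (\ref{HJ}),
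\[
D_\tau\varphi_\varepsilon=\frac12\chi_\varepsilon e^{-l}\Big(|\nabla l|^2-R+\frac l\tau\Big)
\]
almost everywhere. By (\ref{integrable}) and dominated convergence,
\[
\cV(\tau_2)-\cV(\tau_1)=\frac12\int_{\tau_1}^{\tau_2}\!\int_M\Big(|\nabla l|^2+R+\frac{l-n}\tau\Big)v\,dg\,d\tau.
\]
Together with (\ref{moment}), this is (\ref{monotone}).
\end{proof}

\section{Asymptotic Shrinking Gradient Ricci Soliton}

We can now carry out the blow-down argument of \cite[Section 11.2]{P} and \cite[Section 6]{CZ1} without a curvature bound. We use the notation (\ref{rescale}).

\begin{thm}\label{limit}
Let $(M^n,g,Z)_{\tau\in[0,\infty)}$ be a complete ancient flow with drift. Let $\tau_i\to\infty$, $b>1$, and $\sup_il(x_i,\tau_i)<\infty$. Let $(N^n,x_\infty)$ be a pointed manifold, exhausted by open sets $U_i$. Suppose that there are embeddings $\Phi_i:U_i\to M$ with $\Phi_i(x_\infty)=x_i$, such that $\Phi_i^*(g_i,Z_i)$ converges in $C^\infty_{\mathrm{loc}}(N\times[1,b))$ to a flow $(g_\infty,Z_\infty)$.

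Then a subsequence of $l_i\circ\Phi_i$ converges locally uniformly on $N\times(1,b)$ to a smooth function $f$, and on the limit flow
\begin{equation}\label{soliton}
Ric+\nabla^2f=\frac{g_\infty}{2\tau},\qquad f=\tau\big(R+|\nabla f|^2\big).
\end{equation}
If moreover $Z=0$ and $g_\infty(1)$ is complete, then $g_\infty$ is the canonical form of a complete shrinking gradient Ricci soliton. In particular, all its time slices are complete.
\end{thm}

\begin{proof}
We suppress $\Phi_i$ from the notation. Since $R\ge0$, we have $l_i\ge0$. Following a minimizer to $(x_i,1)$ by a path in $N$ shows that the $l_i$ are uniformly bounded above on compact subsets of $N\times(1,b)$. By Lemma \ref{semiconcave} they are locally uniformly Lipschitz and semiconcave. So a subsequence converges locally uniformly to a locally Lipschitz, semiconcave function $f$.

When concave functions converge, their differentials converge at every point where they and their limit are all differentiable. Hence the space-time differentials of $l_i$ converge to that of $f$ almost everywhere, and they are locally uniformly bounded. In particular, $f$ satisfies (\ref{HJ}) almost everywhere.

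Let $v_i$ and $\nu_{i,\tau}$ be the objects of Section 5 for $(g_i,Z_i)$, and let $\varphi\in C_c^\infty(N\times(1,b))$. The upper bound for $l_i$ gives $|\varphi|\le Cv_i$ for large $i$. By (\ref{monotone}),
\[
\Big|\int_1^b\!\int\varphi\,d\nu_{i,\tau}\,d\tau\Big|\le2C\big(\cV(\tau_i)-\cV(b\tau_i)\big).
\]
The right-hand side tends to zero, because $\cV$ is finite, nonnegative, and nonincreasing. Passing to the limit in (\ref{nu}), we find that
\begin{equation}\label{equality}
2\Delta f-|\nabla f|^2+R+\frac{f-n}\tau=0
\end{equation}
weakly on $N\times(1,b)$. Subtracting (\ref{equality}) from (\ref{HJ}) gives
\[
D_\tau f-\Delta f+|\nabla f|^2-R+\frac n{2\tau}=0.
\]
So $u=(4\pi\tau)^{-\frac n2}e^{-f}$ is a positive, locally Lipschitz weak solution of the linear equation $(D_\tau-\Delta+R)u=0$. Therefore $u$ and $f$ are smooth. Lemma \ref{harnack} and (\ref{equality}) give the first equation in (\ref{soliton}). Inserting its trace into (\ref{equality}) gives the second.

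Suppose now that $Z=0$ and that $g_\infty(1)$ is complete. By (\ref{HJ}) and (\ref{soliton}) we have $\partial_\tau f=-|\nabla f|^2$. Hence the gradient vector field satisfies
\[
\partial_\tau\nabla f=-2Ric(\nabla f)-2\nabla^2f(\nabla f)=-\frac1\tau\nabla f,
\]
so $W=\tau\nabla f$ does not depend on $\tau$. The formula $f=\tau R+\tau^{-1}|W|^2$ extends $f$ smoothly to $\tau=1$, and (\ref{soliton}) persists there.

At $\tau=1$ we have $|\nabla f|^2\le f$, so $\sqrt{f+1}$ is $\frac12$-Lipschitz. Thus $W$ grows at most linearly with respect to $g_\infty(1)$, and it generates a global flow $\Theta_s$. The soliton equation reads $L_Wg_\infty=g_\infty-\tau\partial_\tau g_\infty$. It follows that $\tau^{-1}\Theta_{\log\tau}^*g_\infty(\tau)$ is constant in $\tau$, that is,
\[
g_\infty(\tau)=\tau\,\Theta_{-\log\tau}^*g_\infty(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
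Let $\hat g$ be the flow built from the breather in Section 3. By Proposition \ref{ancient}, Theorem \ref{limit} applies with $N=M$, $g_\infty=\hat g$, $Z=0$, and any $b>\lambda$. So $\hat g|_{[1,\lambda]}$, which is the given breather, is a part of the canonical form of a shrinking gradient Ricci soliton.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_soliton}]
Apply Proposition \ref{ancient} and Theorem \ref{limit} to $\hat g(s)=sg$ and $\hat Z(s)=X/s$, with $b=2$. The limit metric is $\tau g$. At any fixed $\tau\in(1,2)$, the equations (\ref{soliton}) become
\[
Ric_g+\nabla^2f=\tfrac12g,\qquad R_g+|\nabla f|_g^2=f.
\]
Hence $Y=X-\nabla^gf$ is a Killing field of $g$.

Fix $o\in M$ and let $r=d_g(o,\cdot)$. Since $R_g\ge0$, we have $|\nabla f|\le r/2+C$ as above. The quantity $\langle Y,\sigma'\rangle$ is constant along every geodesic $\sigma$. Therefore
\[
|\langle X,\sigma'\rangle|\le\frac r2+C+|Y(o)|
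\]
along each unit speed minimizing geodesic from $o$. By the first variation of length, the upper right derivative of $r$ along an integral curve of $X$ or $-X$ has the same bound. So $r$ stays bounded on finite time intervals, and $X$ is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_ancient}]
Assumptions (2) and (3) are the hypotheses of Hamilton's compactness theorem \cite{H} in its form with curvature bounds depending on the radius; see \cite{T1}. It provides a smooth subsequential limit $(N,g_\infty(\tau),x_\infty)_{\tau\in[1,2)}$ with $g_\infty(1)$ complete. Theorem \ref{limit} then gives every assertion except (\ref{noloss}), and it shows that all slices of the limit are complete.

Fix $\tau\in(1,2)$ and $A>n$. By (\ref{moment}) and $R\ge0$, we have $\int_Ml_iv_i\,dg_i\le n\cV(\tau_i\tau)$. Since $l_i\ge0$, it follows that
\[
\int_{\{l_i\le A\}}v_i\,dg_i(\tau)\ge\Big(1-\frac nA\Big)\cV(\tau_i\tau).
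\]
The numbers $l_i(x_i,\tau)$ are bounded. By (\ref{quadratic}), the set $\{l_i(\cdot,\tau)\le A\}$ thus lies in $B_{g_i(\tau)}(x_i,\rho)$, with $\rho$ independent of $i$. Because $g_\infty(\tau)$ is complete, for large $i$ this ball lies in the image of the precompact ball $B_{g_\infty(\tau)}(x_\infty,2\rho)$. Letting $i\to\infty$ gives
\[
\int_N(4\pi\tau)^{-\frac n2}e^{-f}\,dg_\infty(\tau)\ge\Big(1-\frac nA\Big)\lim_{s\to\infty}\cV(s).
\]
Now let $A\to\infty$. The opposite inequality follows from Fatou's lemma.
\end{proof}

\section{Further Remarks}\label{sec_remarks}

\subsection{Complete Ricci Flows Are $\cL$-complete}

The $\cL$-completeness condition of \cite{CZ2} asks that minimizing $\cL$-geodesics exist, and that those with fixed endpoint times and with endpoints in a compact set $E$ stay in a compact set. Let $(M,g(\tau))_{\tau\in[0,T]}$ be any complete Ricci flow. For curves ending at a time $\tau<T$, both properties follow from (\ref{chen}) and Proposition \ref{proper}.

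They also hold for $\tau=T$, although $R(\cdot,T)$ need not be bounded below. Let $E'$ be a compact neighborhood of $E$. Let $\gamma:[0,T]\to M$ have endpoints in $E$ and satisfy $\cL(\gamma)\le A$. Take the largest $\delta\le T/2$ with $\gamma([T-\delta,T])\subset E'$. If $\delta<T/2$, then $\gamma$ travels from $\partial E'$ to $E$ in time $\delta$. Since $R\ge-n/(2(T-\tau))$, this forces
\[
A\ge\cL(\gamma)\ge\frac c\delta-C\log\frac T\delta-C.
\]
So $\delta$ has a positive lower bound independent of $\gamma$. Hence $R$ has a uniform lower bound along all such curves, and this is all that the proof of Proposition \ref{proper}(1) and (2) uses.

\subsection{Sharpness of the Distance Estimate}

Consider the cigar soliton $g(t)=(e^{4t}+|x|^2)^{-1}|dx|^2$ on $\mathbb R^2$, whose scalar curvature is $4e^{4t}/(e^{4t}+|x|^2)$. Take $\gamma_1\equiv0$ and $\gamma_2\equiv x$. As $|x|\to\infty$, both $d_a(0,x)-d_b(0,x)$ and the sum of the integrals in (\ref{distance}) tend to $2(b-a)$. Since $b-a$ can be arbitrarily large, the coefficient of the integrals cannot be lowered, even if the constant $4\sqrt{2n}$ is increased.

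\subsection{The Hypotheses of Theorem \ref{main}}

Completeness is necessary. By the Cauchy--Kovalevskaya theorem, the problem
\[
w_{xx}=e^w(w_s-1),\qquad w(0,s)=2\sin s,\qquad w_x(0,s)=0
\]
has a solution for $|x|<\varepsilon$ which is $2\pi$-periodic in $s$. With $s=-\log|t|$, the metrics
\[
g(t)=|t|\,e^{w(x,s)}(dx^2+d\theta^2),\qquad t<0,
\]
form a Ricci flow on $(-\varepsilon,\varepsilon)\times\mathbb S^1$ with $g(e^{-2\pi}t)=e^{-2\pi}g(t)$. Its scalar curvature is $(1-w_s)/|t|$. For small $\varepsilon$ this is everywhere negative at $s=0$ and everywhere positive at $s=\pi$. So this shrinking breather is not self-similar.

Connectedness, which supplied the path $c$ in Proposition \ref{ancient}, is also necessary. Let $h(t)$, $t<0$, be the King--Rosenau solution on $\mathbb S^2$. Give the $k$-th component of $\mathbb S^2\times\mathbb Z$ the metric $2^{-k}h(2^kt)$. The shift of components makes this a shrinking breather. Each component is complete, and none is a soliton.

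\end{document}
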